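\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{{\sc Remark}}
\newtheorem{definition}[lemma]{{\sc Definition}}
\numberwithin{equation}{section}

\def\BC{{\mathbb C}}\def\BF{{\mathbb F}}\def\BG{{\mathbb G}}
\def\BQ{{\mathbb Q}}\def\BR{{\mathbb R}}\def\BZ{{\mathbb Z}}
\def\CA{{\mathcal A}}\def\CC{{\mathcal C}}\def\CO{{\mathcal O}}
\def\CX{{\mathcal X}}
\def\GM{{\mathfrak M}}\def\GX{{\mathfrak X}}
\def\Gm{{\mathfrak m}}\def\Go{{\mathfrak o}}\def\Gp{{\mathfrak p}}
\def\oK{{\overline K}}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
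\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Mon}{Mon}
\def\CEnd{\mathop{{\mathcal E}nd}\nolimits}

\begin{document}
\title[Quantum tori and the period-index problem]
{Quantum tori at roots of unity and the period-index problem
for hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Huybrechts' conjectural bound
$\ind(\alpha)\mid\per(\alpha)^{\dim X/2}$, away from finitely many primes,
for projective hyperk\"ahler manifolds $X$ of arbitrary deformation type
and Picard number at least two. For Picard number one and $b_2\geqq4$ we
obtain it for non-special classes.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $X$ be a smooth projective variety over $\BC$, and let
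$\alpha\in\Br(X)$. The period $\per(\alpha)$ is the order of $\alpha$. The
index $\ind(\alpha)$ is the degree of the central division algebra over
$\BC(X)$ representing $\alpha$. These integers have the same prime factors,
and the period-index problem asks for which exponents $e$ one has
$\ind(\alpha)\mid\per(\alpha)^e$. For surfaces one can take $e=1$, by de
Jong \cite{dJ}. In general some exponent depending on $X$ exists \cite{HM},
but good exponents are known only for special classes of varieties.

\subsection{}
By a hyperk\"ahler manifold we mean a simply connected compact K\"ahler
manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form.
For projective $X$ of dimension $2n$, Huybrechts \cite{Hu2} conjectured
\begin{equation}\label{eq:conj}
\ind(\alpha)\mid\per(\alpha)^{n}.
\end{equation}
He treated Hilbert schemes of K3 surfaces, and also Lagrangian fibrations
when the period is prime to an integer depending on $X$. Under a similar
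coprimality condition, Hotchkiss, Maulik, Shen, Yin and Zhang \cite{HMSYZ}
studied manifolds of $K3^{[n]}$-type. They obtained the exponent $2n$ in
general, and the exponent $n$ for most classes when the Picard number is at
least two. Bottini and Huybrechts \cite{BH} removed the condition on the
Picard number for non-special classes.

The results for $K3^{[n]}$-type use vector bundles whose projectivizations
deform with $X$ in all directions, in the spirit of Markman \cite{Ma2} and
O'Grady \cite{OG}. For recent work with such sheaves on other known
deformation types see \cite{HSh}, \cite{DWZ}. These constructions depend on
explicit members of the deformation class. Our purpose is to give a
construction which needs no such member.

\subsection{}
The method comes from quantum groups at roots of unity. In \cite{T}
Tanisaki studies differential operators on the quantized flag manifold at
an $\ell$-th root of unity $\zeta$ by pushing them forward along the quantum
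Frobenius morphism. Two facts, established in \cite{T1} and \cite{T3}, are
basic there. First, one gets an Azumaya algebra on an ordinary variety, and
on a twisted cotangent bundle of dimension $2n$ its degree is $\ell^n$.
Second, when $\ell$ is a power of a prime $p$ its cohomology can be computed
by reduction to the classical case, since $\zeta$ becomes $1$ in
characteristic $p$.

The number $\ell^n$ is exactly the bound in \eqref{eq:conj}. We will show
that a hyperk\"ahler variety with ordinary reduction at $p$ is the center of
a quantization at $\zeta$, and that both facts hold for this quantization.

\subsection{}
We fix a deformation class $\CC$ of hyperk\"ahler manifolds of dimension
$2n$ with $b_2\geqq4$. Let $(\Lambda,q)$ be the lattice $H^2(X,\BZ)$,
$X\in\CC$, with its Beauville--Bogomolov form, and write
$q(\lambda)=(\lambda,\lambda)$. By the Fujiki relations and Yau's theorem
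there are positive rational numbers $c$, $a$ such that
\begin{equation}\label{eq:Fujiki}
\int_X\frac{\lambda^{2n}}{(2n)!}=c\,q(\lambda)^n,\qquad
\int_X\frac{c_2(X)}{24}\frac{\lambda^{2n-2}}{(2n-2)!}
=nca\,q(\lambda)^{n-1}
\end{equation}
(see \cite{Hu1}). We consider primes $p$ satisfying
\begin{itemize}
\item[(a1)] $p>2n+1$,
\item[(a2)] $c$, $a$ and the discriminant of $\Lambda$ are $p$-adic units,
and $H^3(X,\BZ)$ has no $p$-torsion,
\item[(a3)] $p$ is not one of the finitely many exceptions in Proposition
\ref{prop:model} and Lemma \ref{lem:mon}.
\end{itemize}
Let $N$ be the product of the remaining primes. It depends only on $\CC$.

Let $X\in\CC$ be projective, and let $\alpha\in\Br(X)$ have period $\ell$
prime to $N$ and to the discriminant of $\NS(X)$. Then
$\alpha=\exp(2\pi iB/\ell)$ for an integral class $B$ orthogonal to
$\NS(X)$, unique modulo $\ell$. One calls $\alpha$ \emph{non-special} if
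$q(B)$ is prime to $\ell$.

\begin{theorem}\label{thm:main}
Let $X\in\CC$ be projective, and let $\alpha\in\Br(X)$ have period prime
to $N$.
\begin{itemize}
\item[(i)] We have $\ind(\alpha)\mid\per(\alpha)^{2n}$.
\item[(ii)] Assume also that $\per(\alpha)$ is prime to the discriminant of
$\NS(X)$. If the Picard number of $X$ is at least two, or if $\alpha$ is
non-special, then $\ind(\alpha)\mid\per(\alpha)^{n}$.
\end{itemize}
\end{theorem}

The condition $b_2\geqq4$ is automatic when the Picard number is at least
two. The exponent $n$ in \eqref{eq:conj} cannot be lowered for any $\CC$
(Remark \ref{rem:sharp}).

\subsection{}
Theorem \ref{thm:main} is deduced from an existence theorem. Let $r$ be a
power of a prime not dividing $N$. An Azumaya algebra $\CA$ of degree $r$ on
$X\in\CC$ has a topological class
\[
b(\CA)\in H^2(X,\mu_r)=r^{-1}H^2(X,\BZ)/H^2(X,\BZ).
\]
We fix signs so that $b(\CEnd E)=c_1(E)/r$ and the Brauer class of $\CA$ is
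$\exp(2\pi i\,b(\CA))$.

\begin{theorem}\label{thm:exist}
Let $\ell>1$ be a power of a prime not dividing $N$. Let $X\in\CC$, not
necessarily projective, and let $B\in H^2(X,\BZ)$ satisfy
$q(B)\equiv-a\pmod\ell$. Then there is an Azumaya algebra $\CA$ of degree
$\ell^n$ on $X$, stable for some K\"ahler class, such that $b(\CA)=B/\ell$
and
\begin{equation}\label{eq:inv}
H^*(X,\CA)=H^*(X,\CO_X),\qquad
\ch_2(\CA)=\frac{\ell^{2n-2}-\ell^{2n}}{12}\,c_2(X).
\end{equation}
\end{theorem}

For K3 surfaces $a=2$, and these are the endomorphism algebras of twisted
spherical bundles. For $K3^{[n]}$-type, rigid bundles of rank $\ell^n$ were
constructed in \cite{OG}, \cite{Ma2}.

\subsection{}
Let us explain the construction. We choose a member of $\CC$ with a smooth
$p$-adic model $\GX$ whose special fiber $Y$ is ordinary. We find a class in
$H^2(\GX_\oK,\BZ/\ell)$ whose logarithmic differential is a symplectic form
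on $Y$. By a Darboux lemma, this class is formally locally a sum of only $n$
symbols. Its Brauer class is therefore locally represented by a quantum
torus at $\zeta$, whose reduction is the commutative algebra
$\CO_Y^{1/\ell}$. We show that these local orders are unique up to
isomorphism and can be glued. The glued algebra is Azumaya on the generic
fiber, and \eqref{eq:inv} is read off from the special fiber. Twistor lines
then carry it to all members of $\CC$.

Several ingredients are due to others. Bezrukavnikov and Kaledin \cite{BeK}
constructed Azumaya algebras deforming the Frobenius direct image of $\CO$
for locally exact symplectic forms in characteristic $p$ (see also \cite{BV}
and \cite{Ka}). In \cite[Section 1.3]{BeK} they ask for a parallel theory
for forms fixed by the Cartier operator, which is the case occurring here.
The link between $K_2$ and quantization at roots of unity appears in
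\cite{FG} and \cite{Ko}. The transport along twistor lines is Verbitsky's
\cite{V1}, and it was applied to twisted bundles in \cite{HSc}, \cite{Ma1}.
The computation in Section \ref{subsec:class} is a special case of the
theory of Markman \cite{Ma2} and Beckmann \cite{Bec}.

\subsection{}
We do not prove \eqref{eq:conj} without restrictions. Nothing is claimed at
the primes dividing $N$, or when $b_2=3$. At the primes dividing the
discriminant of $\NS(X)$, and for special classes in Picard number one, we
obtain in general only the exponent $2n$ (but see Remark \ref{rem:special}).

\subsection{}
Section 2 produces the model $\GX$ and the symplectic class. Section 3
contains the local theory, and Section 4 the gluing. In Section 5 we prove
Theorem \ref{thm:exist}, and in Section 6 we deduce Theorem \ref{thm:main}.

\subsection{}
We set $k=\overline{\BF}_p$ and $W=W(k)$, and fix an algebraic closure $\oK$
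of $W[1/p]$. In Sections 2--5 we fix $\ell=p^m$ with $m\geqq1$ and a
primitive $\ell$-th root of unity $\zeta\in\oK$, by which we trivialize Tate
twists modulo $\ell$. The letter $K$ denotes a finite extension of $W[1/p]$
containing $\zeta$, with ring of integers $\Go$ and uniformizer $\varpi$.
Note that $\zeta\equiv1\pmod\varpi$. The groups $K_2$ are written
additively.

\section{Ordinary reduction}
\subsection{Choice of a model}
The following argument is modeled on the case of K3 surfaces \cite{Og}.

\begin{proposition}\label{prop:model}
For all but finitely many primes $p$ there exist a smooth projective
$W$-scheme $\GX$ and an isomorphism $\oK\cong\BC$ such that
$\GX_\BC\in\CC$ and the special fiber $Y$ satisfies
\begin{itemize}
\item[(o1)] $\Omega_Y^{2n}\cong\CO_Y$, and $Y$ has the same Hodge numbers as
$\GX_\BC$,
\item[(o2)] the Frobenius endomorphism of $H^2(Y,\CO_Y)$ is bijective.
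\end{itemize}
\end{proposition}

\begin{proof}
Take a polarized member of $\CC$ and an algebraic family which is versal for
its polarized deformations. By spreading out we obtain a smooth projective
morphism $f:\CX\to S$ with a relatively ample line bundle $L$, where $S$ is
affine, integral and smooth over $\BZ$. After shrinking $S$ we may assume
the following. The relative canonical bundle is trivial, the sheaves
$R^jf_*\Omega^i_{\CX/S}$ are free and commute with base change, the Hodge
spectral sequence degenerates, and the degree $(L^{2n})$ is invertible.
Moreover, at each point of $S$ the maps induced by the Gauss--Manin
connection $\nabla$ satisfy:
\begin{itemize}
\item[(1)] the kernel of $R^1f_*\Omega^1\to R^2f_*\CO\otimes\Omega^1_S$ is
spanned by $c_1(L)$,
\item[(2)] the map
$f_*\Omega^2\to(R^1f_*\Omega^1/\CO_Sc_1(L))\otimes\Omega^1_S$ is non-zero.
\end{itemize}
Indeed, in characteristic zero the image of the Kodaira--Spencer map is
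identified with $c_1(L)^\perp\subset H^{1,1}$, which is non-zero because
$b_2\geqq4$.

For almost all $p$ the scheme $S_k$ is non-empty. Let $\eta$ generate
$H^2(\CX_k,\CO)$. Let $s\in H^2_{dR}(\CX_k/S_k)$ be its image under the
morphism of complexes $\CO\to\Omega^\bullet$ given by $g\mapsto g^p$. Since
$s$ comes from absolute de Rham cohomology, $\nabla s=0$. It is non-zero on
every closed fiber, because the conjugate spectral sequence degenerates
together with the Hodge spectral sequence. Also $s^{2n}=0$, since
$\eta^{2n}=0$.

Suppose that (o2) fails on all closed fibers. Then $s$ lies in the first
step of the Hodge filtration. By (1) we can write $s=g\sigma+g'c_1(L)$,
where $\sigma$ generates $f_*\Omega^2$. Now (2) gives $g=0$, and $s^{2n}=0$
gives $g'=0$. This is a contradiction.

Hence some point of $S(k)$ satisfies (o2). We lift it to $S(W)$ and let
$\GX$ be the corresponding fiber. Let $F$ be the algebraic closure of $\BQ$
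in the function field of $S$. It is embedded in $\BC$ by construction, and
in $\oK$ by our point. Choose $\oK\cong\BC$ compatibly with these
embeddings. Since $S_\BQ\otimes_F\BC$ is connected, $\GX_\BC$ belongs to
$\CC$.
\end{proof}

From now on we assume $p\nmid N$ and fix such an $\GX$. By (o1) we have
\begin{equation}\label{eq:van}
H^1(Y,\CO_Y)=H^3(Y,\CO_Y)=H^0(Y,\Omega_Y^1)=0.
\end{equation}

\subsection{Brauer group of the special fiber}
\begin{lemma}\label{lem:div}
The group $H^2(Y,\BG_m)$ is $p$-divisible.
\end{lemma}

\begin{proof}
This is a torsion group, and its $p$-primary part is a quotient of the flat
cohomology group $D=H^2(Y,\mu_{p^\infty})$. We show that $D$ is divisible.

Let $Z^1$ be the sheaf of closed $1$-forms, $\iota:Z^1\to\Omega^1_Y$ the
inclusion, and $C$ the Cartier operator. By \eqref{eq:van} the group
$H^2(Y,\mu_p)=H^1(Y,\Omega^1_{\log})$ is the kernel of
\[
\iota-C:H^1(Y,Z^1)\to H^1(Y,\Omega^1_Y).
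\]
By \eqref{eq:van} and (o2) we have $H^1(Y,d\CO_Y)=0$, so $C$ is injective
here. If elements $v_i$ of the kernel satisfy $\sum t_iv_i=0$ with
$t_i\in k$, then $C(\sum t_i^pv_i)=\sum t_i\iota(v_i)=0$, and so
$\sum t_i^pv_i=0$. Applying this to a shortest relation, we see that
$\BF_p$-independent elements of the kernel are $k$-independent. Hence
$\dim_{\BF_p}H^2(Y,\mu_p)\leqq h^{1,1}=b_2-2$. The same bound holds for its
quotient $D[p]$.

By \eqref{eq:van} and (o2), $H^2(Y,W\CO_Y)$ is a cyclic $W$-module. So
$H^2_{\rm cris}(Y/W)$ has at most one slope less than $1$. By Poincar\'e
duality and the hard Lefschetz theorem it has at most one slope greater than
$1$. The rank of $H^2(Y,\BZ_p(1))$ is the multiplicity of the slope $1$
\cite[II.5.5]{Il}, hence is at least $b_2-2$. Thus $D$ contains
$(\BQ_p/\BZ_p)^{b_2-2}$. This subgroup is a direct summand containing
$D[p]$, so it equals $D$.
\end{proof}

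\subsection{Vanishing cycles}
Let $i:Y\to\GX_\Go$ and $j:\GX_K\to\GX_\Go$ be the inclusions, and set
$M^t_K=i^*R^tj_*\BZ/p$. We use the following results of Bloch and Kato
\cite[Theorem 1.4, Corollary 1.4.1]{BlK}.
\begin{itemize}
\item[(b1)] The \'etale sheaves $M_K^t$ and $i^*R^tj_*\BZ/\ell$ are locally
generated by symbols.
\item[(b2)] There is a surjection $\dlog:M^t_K\to\Omega^t_{Y,\log}$ which
sends a symbol of units $\{u_1,\dots,u_t\}$ to
$\dlog\bar u_1\wedge\dots\wedge\dlog\bar u_t$ and kills the symbols having
$\varpi$ as an entry.
\item[(b3)] The sheaf $M^1_K$ has a finite filtration whose graded pieces
are $\BZ/p$ (generated by $\varpi$), $\Omega^1_{Y,\log}$, copies of
$d\CO_Y$, and copies of $\CO_Y$ (given by $g\mapsto1+\varpi^eg$).
\end{itemize}
The maps $\dlog$ are multiplicative and compatible with extensions of $K$.
Set $\Psi^t=\varinjlim_KM^t_K$. We have $\Psi^0=\BZ/p$, and $\Psi^t=0$ for
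$t>2n$ by the affine Lefschetz theorem. There is a spectral sequence
\begin{equation}\label{eq:ss}
H^s(Y,\Psi^t)\Longrightarrow H^{s+t}(\GX_\oK,\BZ/p).
\end{equation}
In particular, a class $\beta\in H^2(\GX_\oK,\BZ/\ell)$ gives, after
reduction modulo $p$, a form $\dlog\beta\in H^0(Y,\Omega^2_Y)$.

\begin{proposition}\label{prop:beta}
There is $\beta\in H^2(\GX_\oK,\BZ/\ell)$ such that $\dlog\beta$ is
non-degenerate at every point of $Y$.
\end{proposition}

\begin{proof}
By (b3) and \eqref{eq:van}, every global section of $M^1_K$ comes from
$K^\times$. Hence $H^0(Y,\Psi^1)=0$, and $H^2(Y,\BZ/p)$ injects into
$H^2(\GX_\oK,\BZ/p)=\Lambda/p\Lambda$. By (o2) and the Artin--Schreier
sequence there is a non-zero $u\in H^2(Y,\BZ/p)$.

The $p$-cohomological dimension of $Y$ is at most $2n$. So $u^{2n}=0$, and
$q(u)=0$ in $\BF_p$ by \eqref{eq:Fujiki}. Choose
$\beta\in\Lambda/\ell\Lambda$ with $(u,\beta)\ne0$ in $\BF_p$. Polarizing
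\eqref{eq:Fujiki} we get
\[
\int u^n\beta^n=c\,2^n(n!)^2(u,\beta)^n\ne0\quad\text{in }\BF_p.
\]
By \eqref{eq:ss} and (b2) we have a surjection
\[
\BZ/p\cong H^{4n}(\GX_\oK,\BZ/p)=H^{2n}(Y,\Psi^{2n})
\longrightarrow H^{2n}(Y,\Omega^{2n}_{Y,\log}).
\]
The target is non-zero, since it surjects onto the fixed points of $C$ on
$H^{2n}(Y,\Omega_Y^{2n})\cong k$. Hence the map is bijective. It sends
$u^n\beta^n$ to $u^n\cup(\dlog\beta)^n$, so $(\dlog\beta)^n\ne0$. By (o1)
this form vanishes nowhere.
\end{proof}

We fix such a $\beta$. Enlarging $K$, we choose a class in
$H^2(\GX_K,\BZ/\ell)$ mapping to it, again denoted by $\beta$.

\section{Quantum tori}
\subsection{Symbols}
Let $S$ be a local ring with residue field $k$. Then $K_2(S)$ coincides with
the Milnor $K$-group \cite{vdK}. Hence, for a proper ideal $I$, the map
$K_2(S)\to K_2(S/I)$ is surjective, and its kernel is generated by the
symbols $\{1+g,u\}$ with $g\in I$, $u\in S^\times$. The next lemma is
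standard.

\begin{lemma}\label{lem:K2}
Assume that $p$ is nilpotent in $S$ and $I^2=0$. There is a homomorphism
$I\otimes_S\Omega^1_{S/\BZ}\to K_2(S)$ sending $g\otimes\dlog u$ to
$\{1+g,u\}$. Its image is the kernel of $K_2(S)\to K_2(S/I)$.
\end{lemma}

\begin{proof}
The Dennis--Stein symbols \cite[III.5.11]{We} satisfy
$\langle g,x\rangle=-\langle x,g\rangle$ and
\[
\langle g,x\rangle+\langle g,y\rangle=\langle g,x+y-gxy\rangle,\qquad
\langle g,xy\rangle=\langle gx,y\rangle+\langle gy,x\rangle.
\]
Moreover $\langle g,u\rangle=\{1-gu,u\}$ for a unit $u$. These relations
show that $\langle g,x\rangle$ is additive in $g\in I$. For $g\in I$ they
also show that $\langle g,gx\rangle$ is killed by $2$ and by a power of $p$,
hence is zero. So $\langle g,x\rangle$ is additive in $x$, and
$x\mapsto\langle\,\cdot\,,x\rangle$ is a derivation from $S$ to
$\Hom_\BZ(I,K_2(S))$. The required map is
$g\otimes dx\mapsto\langle-g,x\rangle$.
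\end{proof}

\subsection{Darboux lemma}
Set $\widehat R=\Go[[z_1,\dots,z_{2n}]]$ and $R_0=\widehat R/\varpi$, and
let $\Gm$ be the maximal ideal of $R_0$.

\begin{proposition}\label{prop:Darboux}
Let $\kappa\in K_2(\widehat R)$, and assume that
$\dlog\kappa\in\Omega^2_{R_0}$ is non-degenerate. Then there are units
$x_i,y_i$ $(1\leqq i\leqq n)$ and $w$ of $\widehat R$ such that the images
of the elements $x_i-1$, $y_i-1$ generate $\Gm$, and
\begin{equation}\label{eq:Darboux}
\kappa\equiv\sum_{i=1}^n\{x_i,y_i\}+\{w,1+\varpi\}
\pmod{\ell K_2(\widehat R)}.
\end{equation}
\end{proposition}

\begin{proof}
We first work in $R_0$. Since $K_2(k)=0$, Lemma \ref{lem:K2} shows that the
image of $\kappa$ in $K_2(R_0/\Gm^2)$ comes from
$(\Gm/\Gm^2)^{\otimes2}$. Symmetric tensors map to zero, and the alternating
part is the value of $\dlog\kappa$ at the origin. A symplectic basis
therefore gives $x_i,y_i\in1+\Gm$ such that the $x_i-1$, $y_i-1$ generate
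$\Gm$ and $\kappa=\sum\{x_i,y_i\}$ in $K_2(R_0/\Gm^2)$.

Suppose that this equality holds in $K_2(R_0/\Gm^j)$ for some $j\geqq2$. By
Lemma \ref{lem:K2} the difference in $K_2(R_0/\Gm^{j+1})$ has the form
\begin{equation}\label{eq:err}
\sum_i\bigl(\{1+g_i,y_i\}+\{x_i,1+h_i\}\bigr)
\end{equation}
with $g_i,h_i\in\Gm^j$. Replace $x_i$ by $x_i(1+g_i)$ and $y_i$ by
$y_i(1+h_i)$. The cross terms $\{1+g_i,1+h_i\}$ vanish in
$K_2(R_0/\Gm^{j+1})$, because $dh_i\in\Gm\,\Omega^1$. Hence the equality now
holds modulo $\Gm^{j+1}$. In the limit we obtain $x_i,y_i$ such that
$\delta=\kappa-\sum\{x_i,y_i\}$ vanishes in every $K_2(R_0/\Gm^j)$.

Consider the maps
\[
K_2(R_0)/p^m\xrightarrow{\ \dlog\ }W_m\Omega^2_{R_0}
\longrightarrow\varprojlim_jW_m\Omega^2_{R_0/\Gm^j}.
\]
The first is injective by the Bloch--Gabber--Kato theorem for regular local
$\BF_p$-algebras \cite[Theorem 5.1]{Mo}. The second is bijective by the
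continuity of the de Rham--Witt complex of $R_0$ (see \cite{GH},
\cite[Section 2]{Mo}). Hence $\delta\in\ell K_2(R_0)$.

Lift $x_i,y_i$ to $\widehat R$ and put $w=1$. After changing $\kappa$ by an
element of $\ell K_2(\widehat R)$, the two sides of \eqref{eq:Darboux} agree
in $K_2(\widehat R/\varpi)$. Suppose that they agree in
$K_2(\widehat R/\varpi^j)$, and set $S=\widehat R/\varpi^{j+1}$. The
elements $x_i,y_i$ form a $p$-basis of $R_0$. So
$\Omega^1_{S/\BZ}\otimes_SR_0$ is generated by the $\dlog x_i$, the
$\dlog y_i$ and $\dlog(1+\varpi)$. By Lemma \ref{lem:K2} the difference in
$K_2(S)$ is the sum of \eqref{eq:err} and $\{1+e,1+\varpi\}$, where
$g_i,h_i,e\in\varpi^jS$.

Modify $x_i,y_i$ as before. The tensor $g_i\otimes dh_i$ lies in
$\varpi^jS\otimes d\varpi$, so the cross terms also have the form
$\{1+e',1+\varpi\}$. All such terms are absorbed by modifying $w$. Thus we
can achieve equality in $K_2(\widehat R/\varpi^j)$ for any given $j$. For
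large $j$ the elements of $1+\varpi^j\widehat R$ are $\ell$-th powers, and
the kernel of $K_2(\widehat R)\to K_2(\widehat R/\varpi^j)$ lies in
$\ell K_2(\widehat R)$.
\end{proof}

Let $y\in Y$ be a closed point, and identify $\widehat R$ with the completed
local ring of $\GX_\Go$ at $y$. By (b1) the restriction of $\beta$ to
$\widehat R[1/p]$ has the form $\kappa+\{w',\varpi\}$ with
$\kappa\in K_2(\widehat R)$. By Proposition \ref{prop:beta} we may apply
Proposition \ref{prop:Darboux} to $\kappa$. We now replace $K$ by
$K(\varpi^{1/\ell},(1+\varpi)^{1/\ell})$, and change $\Go$, $\varpi$,
$\widehat R$ accordingly. Then at every closed point $y$ we have
\begin{equation}\label{eq:local}
\beta=\sum_{i=1}^n\{x_i,y_i\}\quad\text{in }H^2(\widehat R[1/p],\BZ/\ell),
\end{equation}
with $x_i,y_i$ as in Proposition \ref{prop:Darboux}.

\subsection{Frobenius orders}
Fix a $\BG_m$-gerbe on $\GX_K$ whose class is the image of
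$\beta\in H^2(\GX_K,\mu_\ell)$. In this section and the next, twisted
bundles are taken with respect to this gerbe.

\begin{definition}
Let $V$ be \'etale over $\GX_\Go$, or the spectrum of a henselized or
completed local ring of $\GX_\Go$. A \emph{Frobenius order} on $V$ is a pair
$(E,A)$. Here $E$ is a twisted vector bundle of rank $\ell^n$ on $V_K$, and
$A$ is a locally free $\CO_V$-algebra of finite rank with an identification
$A[1/\varpi]=\CEnd E$. We require that $A/\varpi A$ be isomorphic to
$(\CO_V/\varpi)^{1/\ell}$ as an $\CO_V$-algebra.
\end{definition}

The last isomorphism is unique, since $(\CO_V/\varpi)^{1/\ell}$ is reduced.
Let $R$ be the henselization of $\GX_\Go$ at a closed point of $Y$.

\begin{proposition}\label{prop:locex}
There is a Frobenius order on $\Spec R$.
\end{proposition}

\begin{proof}
Take $x_i,y_i$ as in \eqref{eq:local}. Let $A$ be the quantum torus
generated over $\widehat R$ by $X_i,Y_i$ $(1\leqq i\leqq n)$ with the
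relations
\[
X_i^\ell=x_i,\qquad Y_i^\ell=y_i,\qquad X_iY_i=\zeta Y_iX_i,
\]
where generators with different indices commute. It is free of rank
$\ell^{2n}$. The algebra $A[1/p]$ is a tensor product of symbol algebras. So
it is Azumaya, and its class is the image of \eqref{eq:local} (after passing
to the opposite algebra, if the sign convention requires it). Since
$\zeta\equiv1\pmod\varpi$, we have
\[
A/\varpi A=R_0[x_i^{1/\ell},y_i^{1/\ell}]=R_0^{1/\ell}
=\widehat R\otimes_R(R/\varpi)^{1/\ell}.
\]
Thus a Frobenius order exists over $\widehat R$.

For an $R$-algebra $T$, consider the data of a free $T$-algebra $A$ of rank
$\ell^{2n}$, a twisted bundle $E$ on $\Spec T[1/\varpi]$, and isomorphisms
$A[1/\varpi]\cong\End E$ and $A/\varpi\cong T\otimes_R(R/\varpi)^{1/\ell}$.
Their isomorphism classes form a functor commuting with filtered colimits.
The assertion now follows from Artin approximation \cite{Ar}.
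\end{proof}

The next proof follows the usual depth arguments for the factoriality of
regular local rings.

\begin{proposition}\label{prop:uniq}
Any two Frobenius orders $(E,A)$, $(E',A')$ on $\Spec R$ are isomorphic.
The automorphism group of $(E,A)$ is $\varpi^\BZ\times A^\times$.
\end{proposition}

\begin{proof}
A bar will denote reduction modulo $\varpi$. Since $\bar A$ is a domain,
every unit of $A[1/\varpi]$ lies in $\varpi^\BZ A^\times$. This gives the
second assertion.

Choose a finitely generated $(A',A)$-subbimodule $M$ of $\Hom(E,E')$ with
$M[1/\varpi]=\Hom(E,E')$. Replacing it by its double dual, we may assume
that $M$ is reflexive over $R$. Then $\bar M$ is torsion free of rank one
over the commutative regular ring $\bar A$. We claim that $M_\Gp$ is
projective over $A_\Gp$ for all primes $\Gp$ of $R$.

This is clear if $\varpi\notin\Gp$. If $\varpi\in\Gp$, then $A_\Gp$ is a
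local ring, and by Nakayama's lemma $M_\Gp$ is free if and only if
$\bar M_\Gp$ is free over $\bar A_\Gp$. So the claim holds when $\Gp$ has
height at most two. At $\Gp=(\varpi)$ the map $A'\to\End_A(M)$ reduces to a
homomorphism between field extensions of the same degree, hence is
bijective. It is also bijective after inverting $\varpi$. Both sides are
reflexive, so
\begin{equation}\label{eq:End}
\End_A(M)=A'.
\end{equation}

Suppose that $\Gp$ is minimal among the primes where the claim fails. Its
height $h$ is at least three. Localize at $\Gp$, and let $U$ be the
punctured spectrum. On $U$ the module $M$ is locally projective over $A$,
hence locally free over $R$. Since $\bar A$ is factorial, $\bar M$ is
isomorphic to an ideal of finite colength in $\bar A$.

Assume $h\geqq4$. Then $H^2_\Gp(\bar M)=H^2_\Gp(\bar A)=0$, so $\varpi$ acts
surjectively on $H^2_\Gp(M)$. This module has finite length, and therefore
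vanishes. Since also $H^1_\Gp(M)=0$, we get
$\bar A/\bar M=H^1_\Gp(\bar M)=0$. This is a contradiction.

Assume $h=3$. Then $\bar M$ has projective dimension one over $\bar A$. So
$M$ has a minimal free resolution $0\to A^t\to A^s\to M\to0$ with $t>0$, and
$\Ext^1_A(M,M)\ne0$ by Nakayama's lemma. On the other hand, a self-extension
of $M$ is locally split on $U$. By \eqref{eq:End} the obstruction to
splitting it on $U$ lies in $H^1(U,A')=H^2_\Gp(A')=0$. A splitting on $U$
extends, since all the modules have depth at least two. This is again a
contradiction, and the claim is proved.

Thus $M=gA$ for some $g$. As $g$ generates $\Hom(E,E')$ over $\End E$, it is
an isomorphism $E\to E'$. By \eqref{eq:End} we have $A'=gAg^{-1}$.
\end{proof}

\section{Azumaya property}
\subsection{Gluing}
\begin{theorem}\label{thm:glue}
There is a locally free algebra $\CA$ of rank $\ell^{2n}$ on $\GX_\Go$ such
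that $\CA/\varpi\CA\cong\CO_Y^{1/\ell}$ and $\CA|_{\GX_K}$ is an Azumaya
algebra.
\end{theorem}

\begin{proof}
Frobenius orders form a stack on the \'etale site of $\GX_\Go$. Let $\GM$ be
its inverse image on the \'etale site of $Y$. By Propositions
\ref{prop:locex} and \ref{prop:uniq} its stalks at closed points are
non-empty and connected. Hence $\GM$ is a gerbe.

The automorphism sheaf $\varpi^\BZ\times A^\times$ of a local object
contains the normal subgroups $Z=\varpi^\BZ\times\CO^\times$ and
$U_j=1+\varpi^jA$ $(j\geqq1)$. They are preserved by all isomorphisms in
$\GM$. Dividing the sheaves of isomorphisms by them and stackifying, we
obtain gerbes
\[
\GM'=\GM/\varpi^\BZ U_1,\qquad \GM_j=\GM/ZU_j\quad(j\geqq1).
\]

The gerbe $\GM'$ is banded by $(\CO_Y^{1/\ell})^\times$. The class of
$\GM_1$ is the image of the class of $\GM'$ under the second arrow of the
exact sequence
\[
H^2(Y,\CO_Y^\times)\to H^2(Y,(\CO_Y^{1/\ell})^\times)
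\to H^2(Y,(\CO_Y^{1/\ell})^\times/\CO_Y^\times).
\]
If we identify $\CO_Y^{1/\ell}$ with $\CO_Y$ by the $\ell$-th power map, the
first arrow becomes multiplication by $\ell$. It is surjective by Lemma
\ref{lem:div}. So the second arrow is zero, and $\GM_1$ has a global object.

Since $A/\varpi A$ is commutative, $ZU_j/ZU_{j+1}$ is central in the
automorphism sheaves of $\GM_{j+1}$. It is canonically isomorphic to
$\CO_Y^{1/\ell}/\CO_Y$. The obstruction to lifting a global object of
$\GM_j$ to $\GM_{j+1}$ thus lies in $H^2(Y,\CO_Y^{1/\ell}/\CO_Y)$. This
group vanishes by (o2) and \eqref{eq:van}. We obtain a compatible system of
global objects of the $\GM_j$.

The group $ZU_j$ acts trivially on $A/\varpi^jA$ by conjugation. Our objects
therefore define a compatible system of locally free algebras on the schemes
$\GX_\Go\otimes\Go/\varpi^j$. By Grothendieck's existence theorem it comes
from a locally free algebra $\CA$ on $\GX_\Go$.

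Let $R$ be the henselization at a closed point of $Y$, and let $(E,A)$ be a
Frobenius order on $\Spec R$. The determinant of
$A\otimes_RA^{\rm op}\to\End_R(A)$ is a unit times $\varpi^e$ for some $e$.
Since $\CA\otimes R/\varpi^{e+1}\cong A/\varpi^{e+1}$, the same holds for
$\CA\otimes R$. Every point of $\GX_K$ specializes to a closed point of $Y$,
so $\CA$ is Azumaya on $\GX_K$.
\end{proof}

\begin{remark}
Since we divided by $Z$, the Brauer class of $\CA|_{\GX_K}$ need not be the
image of $\beta$. What we need to know about it is computed in Section
\ref{subsec:class}.
\end{remark}

\subsection{Reduction to the commutative case}
\begin{corollary}\label{cor:X1}
On $X_1=\GX_\BC$ there is an Azumaya algebra $\CA_1$ of degree $\ell^n$
which satisfies \eqref{eq:inv} and is a division algebra at the generic
point.
\end{corollary}

\begin{proof}
Let $\CA_1$ be the base change of $\CA$. By semicontinuity and (o1),
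\[
\dim H^i(X_1,\CA_1)\leqq\dim H^i(Y,\CO_Y^{1/\ell})
=\dim H^i(X_1,\CO_{X_1}).
\]
The trace makes $\CO_{X_1}$ a direct summand of $\CA_1$. This gives the
first formula in \eqref{eq:inv}.

The Grothendieck--Riemann--Roch theorem for the Frobenius morphism gives
\[
\ch(\CO_Y^{1/\ell})\td(Y)=\sum_i\ell^{2n-i}\td_i(Y).
\]
Here $\td_1=0$ and $\td_2=c_2/12$. Chern classes are compatible with
specialization in \'etale cohomology at a prime different from $p$, and the
second formula follows.

Let $K'/K$ be any finite extension, with ring of integers $\Go'$. The stalk
of $\CA\otimes_\Go\Go'$ at the generic point of $Y$ is free over a discrete
valuation ring, and its reduction is the field $k(Y)^{1/\ell}$. So it has no
zero divisors. Passing to the limit over $K'$ gives the last assertion.
\end{proof}

\section{Deformation}
\subsection{Twistor lines}
An Azumaya algebra $\CA$ on $X\in\CC$ is called stable for a K\"ahler class
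$\omega$ if every non-zero coherent right ideal of smaller rank has negative
$\omega$-degree. This is slope stability of the corresponding twisted
bundle. We use the following two results.
\begin{itemize}
\item[(h1)] Suppose that $\CA$ is $\omega$-stable and that $c_2(\CA)$ is a
multiple of $c_2(X)$. Then the underlying projective bundle has a
Hermite--Einstein connection whose curvature is of type $(1,1)$ on every
member $(X_t,\omega_t)$ of the twistor family of $\omega$. The resulting
Azumaya algebras $\CA_t$ are $\omega_t$-polystable, and
$\dim H^i(X_t,\CA_t)$ does not depend on $t$
(\cite{V1}; for twisted bundles see \cite[Section 6]{Ma1} and \cite{Pe}).
\item[(h2)] Any two points in a connected component of the moduli space of
marked hyperk\"ahler manifolds are joined by a chain of twistor lines in
which consecutive lines meet at a manifold with trivial Picard group
(\cite{V2}; see also \cite{Ma1}).
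\end{itemize}

\begin{lemma}\label{lem:twistor}
Let $X\in\CC$, and let $g:H^2(X_1,\BZ)\to H^2(X,\BZ)$ be a parallel
transport operator. There is an Azumaya algebra $\CA$ of degree $\ell^n$ on
$X$, stable for some K\"ahler class, which satisfies \eqref{eq:inv} and
$b(\CA)=g(b(\CA_1))$.
\end{lemma}

\begin{proof}
Realize $g$ by a chain as in (h2). By Corollary \ref{cor:X1} the algebra
$\CA_1$ has no non-zero right ideal of smaller rank. So it is stable for
every K\"ahler class, and (h1) carries it along the first line. The algebras
$\CA_t$ satisfy \eqref{eq:inv}. They are polystable with
$H^0(X_t,\CA_t)=\BC$, hence stable.

At the next vertex the Picard group is trivial, so all coherent sheaves have
degree zero. Stability there means that there is no non-zero right ideal of
smaller rank, and we can repeat the argument. The topological class is
constant along each line.
\end{proof}

\subsection{The topological class}\label{subsec:class}
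Let $X\in\CC$ be projective. The space
\[
HT^2=H^2(X,\CO_X)\oplus H^1(X,T_X)\oplus H^0(X,\wedge^2T_X)
\]
acts on $H^*(X,\BC)$ by contraction. For a vector bundle $E$, set
$v(E)=\ch(E)\sqrt{\td(X)}$. We have
\begin{equation}\label{eq:obs}
\dim\bigl(HT^2\cdot v(E)\bigr)\leqq\dim\Ext^2(E,E).
\end{equation}
Indeed, under the isomorphisms of \cite{CRV} the map
$\mu\mapsto\mu\cdot v(E)$ factors through the natural map
$HH^2(X)\to\Ext^2(E,E)$ (see \cite{Ma2}, \cite{Bec}).

\begin{proposition}\label{prop:class}
We have $b(\CA_1)=B_1/\ell$ for some $B_1\in H^2(X_1,\BZ)$ with
$q(B_1)\equiv-a\pmod\ell$.
\end{proposition}

\begin{proof}
Set $r=\ell^n$, and choose a representative of $b(\CA_1)$ in $r^{-1}\Lambda$
of positive square. By the surjectivity of the period map and the
projectivity criterion \cite{Hu1}, some parallel transport takes it to a
class of type $(1,1)$ on a projective $X\in\CC$. The algebra given by Lemma
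\ref{lem:twistor} then has trivial Brauer class. Write it as $\CEnd E$, and
set
\[
b=c_1(E)/r,\qquad u=e^{-b}v(E),\qquad
P(\lambda)=\int_Xu\,e^\lambda\quad(\lambda\in H^2(X,\BC)).
\]
It suffices to prove the assertion for $b$. By \eqref{eq:inv} we have
\begin{equation}\label{eq:u}
u=r\Bigl(1+\frac{c_2(X)}{24\,\ell^2}
+\text{terms of higher degree}\Bigr).
\end{equation}

Since $H^2(X,\CEnd E/\CO_X)=0$, the projective bundle of $E$ extends to all
small deformations of $X$. As $e^{-b}\ch(E)$ is a characteristic class of
this bundle, $u$ remains a sum of Hodge classes on these deformations. So
$P$ is invariant under their Weil operators. The latter span
$\mathfrak{so}(\Lambda\otimes\BR)$, and hence $P$ is a polynomial in
$q(\lambda)$.

Let $\sigma$ be the symplectic form. Since $\dim\Ext^2(E,E)=1$,
\eqref{eq:obs} gives $HT^2\cdot v(E)=\BC\bar\sigma v(E)$. By the Leibniz
rule, conjugation by $e^{-b}$ preserves the space of operators $HT^2$. So
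$HT^2\cdot u=\BC\bar\sigma u$. Let $\theta$ be the contraction with the
Poisson bivector, normalized to be the Lefschetz dual of multiplication by
$\sigma$. Then $\theta u=\gamma\bar\sigma u$ for some $\gamma\in\BC$.

The operator $\theta$ is self-adjoint for the intersection pairing, and
\[
\theta(\sigma^j\bar\sigma^{j-1})=j(n-j+1)(\sigma\bar\sigma)^{j-1}.
\]
Hence the numbers $m_j=\int_Xu\,(\sigma\bar\sigma)^j$ satisfy
$\gamma m_j=j(n-j+1)m_{j-1}$ for $1\leqq j\leqq n$. It follows that
\[
P(t\sigma+t\bar\sigma)=\sum_{j=0}^n\frac{m_jt^{2j}}{(j!)^2}
=\frac{m_n}{(n!)^2}(t^2+\gamma)^n.
\]
Thus $P$ is a constant times the $n$-th power of a linear function of $q$.
Comparing the two leading coefficients by means of \eqref{eq:Fujiki} and
\eqref{eq:u}, we find
\[
P(\lambda)=c\,\ell^n\bigl(q(\lambda)+a/\ell^2\bigr)^n.
\]

For $\lambda\in\Lambda$ the number $P(b+\lambda)=\int_Xv(E)e^\lambda$ is
$p$-integral by (a1). Therefore
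\begin{equation}\label{eq:int}
q(b+\lambda)+a/\ell^2\in\ell^{-1}\BZ_{(p)}\qquad(\lambda\in\Lambda).
\end{equation}
Taking differences we get $(\ell b,\Lambda)\subset\BZ_{(p)}$. Since
$\Lambda$ is unimodular at $p$ and $rb\in\Lambda$, this gives
$\ell b\in\Lambda$. The case $\lambda=0$ of \eqref{eq:int} now reads
$q(\ell b)\equiv-a\pmod\ell$.
\end{proof}

\begin{remark}\label{rem:sharp}
The class of $\CA_1$ in $\Br(X_1)$ has index $\ell^n$, and its period
divides $\ell$. So no exponent smaller than $n$ is valid on all projective
members of $\CC$, even after excluding finitely many primes.
\end{remark}

\subsection{Proof of Theorem \ref{thm:exist}}
Let $\Mon\subset O(\Lambda)$ be the monodromy group, and set
$\Lambda_p=\Lambda\otimes\BZ_p$. For odd $p$, a unimodular $\BZ_p$-lattice
of rank at least two represents every unit. If its rank is at least three,
it represents every element of $\BZ_p$.

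\begin{lemma}\label{lem:mon}
For all but finitely many primes $p$ and all $m\geqq1$, the group $\Mon$
acts transitively on $\{B\in\Lambda/p^m\Lambda\mid q(B)=-a\}$.
\end{lemma}

\begin{proof}
The group $\Mon$ has finite index in $O(\Lambda)$ \cite{V3}, and $\Lambda$
is indefinite of rank at least four. By the strong approximation theorem,
the preimage of $\Mon$ in $\Spin(\Lambda)$ has open closure in
$\prod_p\Spin(\Lambda_p)$. So it is dense in $\Spin(\Lambda_p)$ for almost
all $p$. Take such a $p$ satisfying (a1) and (a2).

Two elements of our set lift to $B,B'\in\Lambda_p$ with $q(B)=q(B')=-a$. By
Witt's theorem over $\BZ_p$, some $g\in O(\Lambda_p)$ sends $B$ to $B'$. The
lattice $B^\perp$ represents every unit. Composing $g$ with reflections in
vectors of $B^\perp$, we can make its determinant and spinor norm trivial.
Then $g$ comes from $\Spin(\Lambda_p)$.
\end{proof}

Let $X$ and $B$ be as in Theorem \ref{thm:exist}. By Proposition
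\ref{prop:class} and Lemma \ref{lem:mon} there is a parallel transport
operator $g$ with $g(B_1)\equiv B\pmod\ell$. Lemma \ref{lem:twistor} then
gives the required algebra. This proves Theorem \ref{thm:exist}.

\section{Huybrechts' conjecture}
\subsection{}
We now prove Theorem \ref{thm:main}. Recall that $\ind(\alpha)$ divides the
degree of any Azumaya algebra representing $\alpha$, and that
$\ind(\alpha^j)=\ind(\alpha)$ for $j$ prime to $\per(\alpha)$. By primary
decomposition we may assume $\per(\alpha)=\ell=p^m>1$ with $p\nmid N$.

Identify $H^2(X,\BZ)$ with $\Lambda$. For $B\in\Lambda_p$ set
$\alpha_B=\exp(2\pi iB/\ell)$, which depends only on the class of $B$ in
$\Lambda/\ell\Lambda$. By the exponential sequence and (a2), we have
$\alpha=\alpha_B$ for some $B\notin p\Lambda_p$.

\subsection{}
Let us show (i). We claim that there is $D\in\Lambda_p$ with
\[
(B,D)=0,\qquad q(D)=-a-q(B)/4.
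\]
If $q(B)$ is a unit, then $B^\perp$ is unimodular of rank at least three,
and $D$ exists. Otherwise choose $B'$ with $(B,B')=1$. The orthogonal
complement of $B$ and $B'$ is unimodular of rank at least two, so it
represents the unit $-a-q(B)/4$.

The vectors $B_\pm=B/2\pm D$ satisfy $q(B_\pm)=-a$. By Theorem
\ref{thm:exist} the classes $\alpha_{B_\pm}$ are represented by Azumaya
algebras of degree $\ell^n$. Their tensor product has degree $\ell^{2n}$ and
represents $\alpha$.

\begin{remark}
This argument does not use projectivity. Hence, for any $X\in\CC$, every
torsion element of $H^2(X,\CO_X^\times)$ of order prime to $N$ comes from an
Azumaya algebra. For K3 surfaces this holds for all orders \cite{HSc}.
\end{remark}

\subsection{}
Let us show (ii). The lattice $\NS_p=\NS(X)\otimes\BZ_p$ is unimodular, and
we may take $B$ orthogonal to it. It is enough to find $j\in\BZ_p^\times$
and $D\in\NS_p$ such that
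\begin{equation}\label{eq:conic}
j^2q(B)+q(D)=-a.
\end{equation}
Indeed, $\alpha^j=\alpha_{jB+D}$ is then represented by an Azumaya algebra
of degree $\ell^n$, by Theorem \ref{thm:exist}.

Assume that the Picard number is at least two. Since $a$ is a unit and
$p>3$, the number $-a-j^2q(B)$ is a unit for $j=1$ or for $j=2$. This unit
is represented by $\NS_p$.

Assume that $\NS(X)=\BZ L$ and that $\alpha$ is non-special. The smooth
affine conic $j^2q(B)+e^2q(L)=-a$ has at least $p-1\geqq4$ points over
$\BF_p$, and at most two of them have $j=0$. By Hensel's lemma any other
point lifts to a solution of \eqref{eq:conic} with $D=eL$. This proves
Theorem \ref{thm:main}.

\begin{remark}\label{rem:special}
Let $\NS(X)=\BZ L$ and $p\nmid Nq(L)$. If $p\mid q(B)$, then
\eqref{eq:conic} is solvable exactly when $-a\,q(L)$ is a square modulo $p$.
Thus, also in Picard number one, \eqref{eq:conj} holds for all $p$-primary
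classes when $p$ lies in a set of primes of density $1/2$.
\end{remark}

\end{document}
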